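\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[textwidth=15.7cm,textheight=22cm,centering]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\ue}{\mathrm{e}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\ft}{\mathrm{FT}}
\DeclareMathOperator{\rank}{rank}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sS}{\mathscr{S}}
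\newcommand{\sumstar}{\sideset{}{^*}\sum}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Large conductors and large shifts]{Shifted convolution sums for $GL(3)\times GL(2)$\\ with large conductors and large shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda_1(n)$ be the coefficients of a $GL(3)$ automorphic form of analytic conductor $C$, and let $\lambda_2(n)$ be those of a fixed $SL(2,\bZ)$ cusp form. We obtain a power saving for
\[\sum_{n\geq1}\lambda_1(n)\lambda_2(n+h)V\Big(\frac nX\Big)\]
whenever $h\geq1$ and $C(1+h/X)\leq X^{\frac12-\eta}$. The conductor may thus be almost as large as $X^{\frac12}$, or the shift almost as large as $X^{\frac32}$. The main tool is an improvement on the large sieve for the underlying exponential sums. It holds as soon as the product of the two dual lengths is smaller, by a power, than the square of the modulus.
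\end{abstract}

\maketitle

\section{Introduction}

The coefficients of one automorphic form are expected to be uncorrelated with the translates of those of another. We study this question through the sum
\[\sD_h(X)=\sum_{n\geq1}\lambda_1(n)\lambda_2(n+h)V\Big(\frac nX\Big).\]
Here $V$ is a fixed smooth function supported in $[1,2]$, and
\begin{itemize}
\item $\lambda_1(n)$ is the $n$-th coefficient of $L(s,\pi_1)$, where $\pi_1$ is an automorphic representation of $GL(3)$ over $\bQ$ which is unitary cuspidal, or more generally an isobaric sum of unitary cuspidal representations;
\item $\lambda_2(n)$ is the $n$-th normalized Hecke eigenvalue of a holomorphic or Maass cusp form $\pi_2$ for $SL(2,\bZ)$.
\end{itemize}
In the ranges considered below, the trivial bound is $X^{1+\varepsilon}$. Power savings are known in the following cases.
\begin{itemize}
\item For the ternary divisor function $\lambda_1=\tau_3$, the first result is due to Pitt \cite{Pi95}. See \cite{To16,ABL21} for later work that keeps track of the shift.
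\item For an $SL(3,\bZ)$ cusp form, Munshi \cite{Mu13} obtained a power saving by using factorable moduli in Jutila's circle method.
\item Xi \cite{Xi18} sharpened this to $\sD_h(X)\ll X^{\frac{21}{22}+\varepsilon}$ for $1\leq|h|\leq X$, by means of smooth moduli and trace functions.
\item Blomer and Li \cite{BL25} replaced $\lambda_2$ by the divisor function, and Hu and L\"u \cite{HL26} reached the exponent $\frac{21}{22}$ in that case.
\end{itemize}
In the cuspidal results on this list, $\pi_1$ is fixed and the shift is essentially no larger than the length of the sum. We remove both restrictions.

\begin{theorem}\label{thm:main}
For every $0<\eta<\frac12$ there is $\delta>0$ with the following property. If the analytic conductor $C$ of $\pi_1$ and the integer $h\geq1$ satisfy
\begin{equation}\label{eq:range}
C\Big(1+\frac hX\Big)\leq X^{\frac12-\eta},
\end{equation}
then
\[\sD_h(X)\ll X^{1-\delta}.\]
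The implied constant depends only on $\eta$, $V$ and $\pi_2$.
\end{theorem}

For fixed $\pi_1$, including the case $\lambda_1=\tau_3$, the theorem covers all shifts $1\leq h\leq X^{\frac32-\eta}$. For $h\leq X$, it allows any level, central character and archimedean type, subject only to $C\ll X^{\frac12-\eta}$. For instance, it applies to the symmetric square of a newform of fixed weight and level up to $X^{\frac14-\eta}$, and to the Dedekind zeta function of a cubic field of discriminant up to $X^{\frac12-\eta}$.

The range \eqref{eq:range} has a simple meaning. The circle method uses moduli of size $Q\approx X^{\frac12}$, and the two dual sums then have lengths $M\approx QC$ and $N\approx1+h/X$. So \eqref{eq:range} asks that $MN$ be smaller than $Q^2$ by a power. Two well-known problems lie exactly on the boundary $MN=Q^2$. They are the fixed-shift problems for $GL(3)\times GL(3)$, where $(M,N)=(Q,Q)$, and for $GL(4)\times GL(2)$, where $(M,N)=(Q^2,1)$. Our dual lengths come within an arbitrarily small power of these two pairs, but we do not obtain a power saving in either problem. Also, our $\delta$ is exponentially small in $1/\eta$, so we do not improve the exponent of \cite{Xi18} in its own range.

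Theorem \ref{thm:main} rests on an estimate with arbitrary coefficients. For integers $h,k$ coprime to $q$, put
\[\sS_{h,k}(m,n;q)=\sumstar_{a\bmod q}S(m,\overline{ka};q)\,\ue\Big(\frac{ha+n\overline a}{q}\Big),\]
where $S(m,n;q)$ is the Kloosterman sum.

\begin{theorem}\label{thm:sieve}
Fix $0<\kappa<1$, and put $s=\lceil5/\kappa\rceil$ and $\delta_0=2^{-s}\kappa/(2s)$. Let $Q$ be large, and suppose that
\[M\geq Q,\qquad N\geq1,\qquad MN\leq Q^{2-\kappa},\qquad 1\leq|hk|\leq Q^4.\]
Let $\sQ$ be the set defined in \eqref{eq:moduli}, which consists of $\gg Q(\log Q)^{-s-1}$ squarefree numbers $q\asymp Q$ coprime to $hk$. Then, for all complex numbers $\alpha_m$,
\[\sum_{q\in\sQ}\sum_{|n|\leq N}\Big|\sum_{1\leq m\leq M}\alpha_m\sS_{h,k}(m,n;q)\Big|^2\ll Q^{4-\delta_0}\sum_{m}|\alpha_m|^2.\]
The implied constants depend only on $\kappa$.
\end{theorem}

Plancherel's formula and the large sieve give this with $\delta_0=0$. The Plancherel step amounts to writing $\sS_{h,k}$ as a product of Fourier transforms, inversions and multiplications, and this factorization is also used in \cite{HL26}. Note that $M$ may be much larger than the modulus.

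The proof of Theorem \ref{thm:sieve} has three steps. First we take $q=pr$, as in \cite{Mu13}, with $p$ prime and $r$ smooth. Positivity removes the exponential sum modulo $p$, and Gallagher's approach to the large sieve \cite{Ga67} leaves the norm of a unitary operator modulo $r$ restricted to an interval. Next we remove all but one of the prime factors of $r$, one at a time. This is an operator version of the $q$-van der Corput method \cite{HB78,GR90,WX21}. Every operator that occurs is unitary, so nothing is lost against the Plancherel bound. Finally we meet a long word in Fourier transforms modulo a single prime, and we show that the ranks of the associated sheaves grow. Following ranks through such operations is an idea from Katz's work \cite{Ka90,Ka96}.

One more ingredient is needed for large shifts. Wilton's bound, which controls the error in the circle method in \cite{Mu13,Xi18}, becomes too weak. We use a fourth moment in its place.

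\subsection*{Notation and convention}
We put $\ue(t)=\ue^{2\pi it}$. A star restricts a sum to reduced residues, and $\overline a$ is the inverse of $a$ to the relevant modulus. Functions on finite sets carry the Euclidean norm $\|\cdot\|$ for the counting measure, and the same symbol denotes operator norms. The positive numbers $\varepsilon$ and $A$ are arbitrarily small and arbitrarily large, respectively. They may change from line to line, and implied constants may depend on them.

\section{Background on automorphic forms}

Let $k$ be the arithmetic conductor of $\pi_1$, and let $\prod_{j=1}^3\Gamma_{\bR}(s+\mu_j)$ be its archimedean factor. The analytic conductor is $C=k\prod_j(2+|\mu_j|)$.

\begin{lemma}\label{lm:moments}
For $x\geq1$ we have
\[\sum_{n\leq x}|\lambda_1(n)|^2\ll_\varepsilon x(Cx)^\varepsilon,\qquad\sum_{n\leq x}|\lambda_2(n)|^4\ll_{\varepsilon,\pi_2}x^{1+\varepsilon}.\]
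\end{lemma}

For cuspidal representations of degree at most three, the first bound follows from \cite{Br06} or \cite{Li10}. It passes to isobaric sums by the divisor bound. The second follows from the identity $\lambda_2(n)^2=\sum_{d\mid n}\lambda_2(d^2)$ and the first bound for the symmetric square lift \cite{GJ78}.

Let $\chi$ be primitive modulo $q>1$, with $(q,k)=1$ and Gauss sum $\tau(\chi)$. Then $L(s,\pi_1\times\chi)$ is entire, and
\begin{equation}\label{eq:FE}
L(s,\pi_1\times\chi)=\omega(q)\chi(k)\frac{\tau(\chi)^3}{q^{3/2}}(q^3k)^{\frac12-s}\gamma_{\chi(-1)}(s)L(1-s,\widetilde\pi_1\times\overline\chi);
\end{equation}
see \cite{BR94,LRS95}. Here $|\omega(q)|=1$, and $\omega(q)$ is independent of $\chi$. The quotients of gamma factors $\gamma_{\pm1}(s)$ depend only on $\pi_1$. They are holomorphic for $\Re s\leq\frac12$ and have modulus one on $\Re s=\frac12$. By Stirling's formula,
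\begin{equation}\label{eq:stirling}
\gamma_{\pm1}(s)\ll_A\big(Ck^{-1}(1+|s|)^3\big)^{A+\frac12}\qquad(\Re s=-A).
\end{equation}
We need only the part of the Voronoi formula that primitive characters detect.

\begin{lemma}\label{lm:GL3}
Let $g$ be smooth and supported in $[1,2]$, with $g^{(j)}\ll_j1$. Suppose that $1<q\leq X$, $(q,k)=1$, $C\leq X$ and $M\gg q^3CX^{\varepsilon-1}$. There are functions $w_\pm(t;q)\ll(1+|t|)^{-2}$ such that
\begin{align*}
F_q(a)&=\sum_{n\geq1}\lambda_1(n)g\Big(\frac nX\Big)\ue\Big(\frac{an}q\Big),\\
F_q^*(a)&=\Big(\frac Xq\Big)^{\frac12}\sum_\pm\int_\bR w_\pm(t;q)\sum_{m\leq M}\frac{\overline{\lambda_1(m)}}{m^{\frac12-it}}S(m,\pm\overline{ka};q)\,\ud t
\end{align*}
satisfy, for every primitive $\chi$ modulo $q$,
\[\sumstar_{a\bmod q}\overline\chi(a)\big(F_q(a)-F_q^*(a)\big)\ll X^{-A}.\]
\end{lemma}

\begin{proof}
Since $\chi$ is primitive, $\sum_a^*\overline\chi(a)F_q(a)=\tau(\overline\chi)\sum_n\lambda_1(n)\chi(n)g(n/X)$. Let $\widetilde g$ be the Mellin transform of $g$. By Mellin inversion, \eqref{eq:FE} and $\tau(\chi)\tau(\overline\chi)=\chi(-1)q$, this equals
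\[\omega(q)\chi(-k)\tau(\chi)^2\Big(\frac Xq\Big)^{\frac12}\sum_{m\geq1}\frac{\overline{\lambda_1(m)\chi(m)}}{m^{1/2}}\cdot\frac1{2\pi i}\int_{(-A)}\widetilde g(s)\gamma_{\chi(-1)}(s)\Big(\frac{mX}{q^3k}\Big)^{s-\frac12}\ud s.\]
The terms with $m>M$ are negligible by \eqref{eq:stirling} and Lemma \ref{lm:moments}. In the others we move the contour to $\Re s=\frac12$. Opening the Kloosterman sum gives
\[\sumstar_{a\bmod q}\overline\chi(a)S(m,\pm\overline{ka};q)=\chi(\pm k)\tau(\chi)^2\overline\chi(m).\]
Moreover $\chi(-1)\gamma_{\chi(-1)}=\frac12\sum_\pm\chi(\pm1)(\gamma_1\mp\gamma_{-1})$. We may therefore take
\[w_\pm(t;q)=\frac{\omega(q)}{4\pi}\,\widetilde g(\tfrac12+it)\,(\gamma_1\mp\gamma_{-1})(\tfrac12+it)\Big(\frac X{q^3k}\Big)^{it}.\qedhere\]
\end{proof}

For $\pi_2$ we use the usual Voronoi formula \cite[Appendix A]{KMV02}.

\begin{lemma}\label{lm:GL2}
Let $g$ be smooth with compact support in $(0,\infty)$. For $(a,q)=1$,
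\[\sum_{m\geq1}\lambda_2(m)\ue\Big(-\frac{am}q\Big)g(m)=\frac1q\sum_\pm\sum_{n\geq1}\lambda_2(n)\ue\Big(\pm\frac{\overline an}q\Big)\int_0^\infty g(u)\cJ_\pm\Big(\frac{\sqrt{nu}}q\Big)\ud u.\]
The kernels $\cJ_\pm(z)$ are linear combinations of Bessel functions of argument $4\pi z$, and depend only on $\pi_2$.
\end{lemma}

By the standard estimates for Bessel functions, we can write
\begin{equation}\label{eq:bessel}
\cJ_\pm(z)=\sum_{\sigma=\pm1}\ue(2\sigma z)\varOmega_{\pm,\sigma}(z),\qquad z^j\varOmega_{\pm,\sigma}^{(j)}(z)\ll_jz^{-\frac12}\quad(z>0,\ j\geq0).
\end{equation}

\section{Trace functions and exponential sums}

\subsection{Trace functions}
Let $p$ be a prime and $\psi(x)=\ue(x/p)$. By a \emph{sheaf} we mean a geometrically irreducible middle-extension sheaf on $\bP^1_{\bF_p}$ which is pure of weight zero. Its trace function on $\bF_p$ is denoted by $K_\cF$, and its conductor is defined as in \cite{FKM15}. Tensor products are always replaced by their middle extensions. For $x\in\bP^1(\overline{\bF}_p)$ put
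\[a_x(\cF)=\rank\cF-\dim\cF_x+\mathrm{Swan}_x(\cF).\]

\begin{lemma}\label{lm:sheaves}
Let $\cF$ be a sheaf of conductor at most $c$.

$(1)$ If $\cF$ is not geometrically constant, then
\[\sum_{x\in\bF_p}K_\cF(x)\ll_c\sqrt p\qquad\text{and}\qquad\sum_{x\in\bP^1(\overline{\bF}_p)}a_x(\cF)\geq2\rank\cF.\]

$(2)$ Suppose that $\cF$ is not geometrically isomorphic to any $\cL_{\psi(bx)}$. Then there is a sheaf $\ft_\psi\cF$, with the same property and of conductor $O_c(1)$, whose trace function is $y\mapsto-p^{-1/2}\sum_xK_\cF(x)\psi(xy)$. The operations $\ft_\psi$ and $\ft_{\overline\psi}$ are mutually inverse, and
\begin{equation}\label{eq:rank}
\rank\ft_\psi\cF=\rank\ft_{\overline\psi}\cF=\sum_{x\in\bA^1(\overline{\bF}_p)}a_x(\cF)+\sum_\lambda\max(0,\lambda-1),
\end{equation}
where $\lambda$ runs with multiplicity over the breaks of $\cF$ at $\infty$.
\end{lemma}

In (1), the groups $H^0$ and $H^2$ vanish, so the two claims follow from Deligne's theorem \cite{De80} and the Euler--Poincar\'e formula. For (2), see \cite[\S7.3]{Ka90}, in particular Lemma 7.3.9 there, and \cite[\S8]{FKM15} for the conductor.

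\subsection{Words in Fourier transforms}
With the convention $\overline0=0$, we define unitary operators on functions on $\bF_p$ by
\begin{alignat*}{2}
\mathsf Fu(x)&=\frac1{\sqrt p}\sum_yu(y)\psi(xy),\qquad&\iota u(x)&=u(\overline x),\\
\mathsf M_hu(x)&=\psi(h\overline x)u(x),&\mathsf T_tu(x)&=u(x+t).
\end{alignat*}
For $h,j,t\in\bF_p^\times$ put
\[\mathsf A_{h,j}=\mathsf M_{-h}\mathsf T_j\mathsf M_h,\qquad\mathsf B_t=\mathsf F\iota\mathsf T_t\iota\mathsf F^{-1}.\]
An \emph{alternating word} of length $m\geq0$ is a product
\[\mathsf B_{t_m}\mathsf A_{h_m,j_m}\mathsf B_{t_{m-1}}\cdots\mathsf A_{h_1,j_1}\mathsf B_{t_0}\]
in which every parameter is non-zero. The inverse of an alternating word is again alternating.

\begin{lemma}\label{lm:words}
Let $\mathsf W$ be an alternating word of length $m$, and let $u(x)=\psi(a\overline x+bx)$ with $a\neq0$. Then $\langle\mathsf Wu,u\rangle\ll_m\sqrt p$.
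\end{lemma}

\begin{proof}
Say that a sheaf $\cF$ \emph{represents} a function $v$ if its conductor is $O_m(1)$ and $\|v\pm K_\cF\|\ll_m1$ for some choice of sign. Suppose that this holds. Then $\iota v$, $\mathsf T_tv$ and $\mathsf M_hv$ are represented by the corresponding pull-back or twist of $\cF$. Indeed, these operators are unitary, and on $K_\cF$ they agree with the operation on sheaves outside $O_m(1)$ points, where all values are $O_m(1)$. In the same way, $\mathsf F^{\pm1}v$ is represented by a Fourier transform of $\cF$ whenever Lemma \ref{lm:sheaves}(2) applies. This is the case if $\rank\cF\geq2$.

We follow the two numbers
\[d(\cF)=\rank\cF,\qquad e(\cF)=\rank\ft_{\overline\psi}\cF\]
as the letters of $\mathsf W$ are applied to $u$. The initial sheaf $\cL_{\psi(a/x+bx)}$ is ramified at $0$, so Lemma \ref{lm:sheaves}(2) applies to it. By \eqref{eq:rank} it has $(d,e)=(1,2)$.

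\emph{The letter $\mathsf B_t$.} Assume that $e(\cF)>d(\cF)$. Put $\cG=\ft_{\overline\psi}\cF$, which has rank at least $2$. The new sheaf is $\cF'=\ft_\psi(\gamma^*\cG)$, where $\gamma(z)=z/(1+tz)$. Clearly $e(\cF')=e(\cF)$. Applying \eqref{eq:rank} to $\cG$ and to $\gamma^*\cG$, we find
\[d(\cF)\geq\sum_{z\neq\infty}a_z(\cG),\qquad d(\cF')\geq\sum_{z\neq\gamma(\infty)}a_z(\cG).\]
As $\gamma(\infty)=1/t\neq\infty$, every point of $\bP^1$ occurs in at least one of these sums. Lemma \ref{lm:sheaves}(1) now gives $d(\cF)+d(\cF')\geq2e(\cF)$. Hence
\[d(\cF')>e(\cF')\geq2.\]

\emph{The letter $\mathsf A_{h,j}$.} Assume that $d(\cF)>e(\cF)\geq2$. The new sheaf is $\cF'=\cF_1\otimes\cL$, where $\cF_1$ is a translate of $\cF$ and $\cL=\cL_{\psi(h/(x+j)-h/x)}$. Thus $d(\cF')=d(\cF)$ and $e(\cF_1)=e(\cF)$. The sheaf $\cL$ has break $1$ at each $x\in\{0,-j\}$. So if $\rho$ is an irreducible constituent of the inertia representation of $\cF_1$ at such a point, then at least one of $\rho$ and $\rho\otimes\cL$ has break $\geq1$. That one contributes at least $2\dim\rho$ to the corresponding $a_x$. Therefore
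\[a_x(\cF_1)+a_x(\cF')\geq2d(\cF)\qquad(x=0,-j).\]
By \eqref{eq:rank} we get $e(\cF)+e(\cF')\geq4d(\cF)$. Hence
\[e(\cF')>d(\cF')\geq3.\]

The conclusion of each step is the assumption of the next, and the word begins and ends with a letter $\mathsf B$. So $\mathsf Wu$ is represented by a sheaf $\cF$ of rank at least $3$. Lemma \ref{lm:sheaves}(1), applied to $\cF\otimes\cL_{\psi(-a/x-bx)}$, gives $\langle K_\cF,u\rangle\ll_m\sqrt p$. Replacing $\mathsf Wu$ by $\pm K_\cF$ costs $O_m(\|u\|)=O_m(\sqrt p)$.
\end{proof}

We call a matrix indexed by $n,b\in\bF_p$ \emph{standard} if its entries are
\begin{equation}\label{eq:standard}
\mathsf U(n,b)=\frac1p\sum_{y\in\bF_p}\psi(h\overline y+\nu ny+y\overline b)
\end{equation}
for some $h,\nu\in\bF_p^\times$. Such a matrix is unitary, because
\begin{equation}\label{eq:Lambda}
\mathsf U=\Lambda\mathsf F\iota,\qquad\text{where}\quad\Lambda u(n)=(\mathsf F\mathsf M_hu)(\nu n).
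\end{equation}

\subsection{A van der Corput method for operators}
Let $r=\ell_1\cdots\ell_s$ be a product of $s\geq2$ primes $\ell_1<\dots<\ell_s$. By the Chinese remainder theorem, the space of functions on $\bZ/r\bZ$ is the tensor product of the spaces of functions on the $\bF_{\ell_i}$. The translation $\mathsf T_t$ modulo $r$ is the tensor product of the local translations. Let $\Pi$ denote multiplication by the indicator function of the residues $n$ with $|n|\leq N$. We assume that $N\geq1$ and
\begin{equation}\label{eq:short}
6\ell_s^2N\leq r.
\end{equation}
In particular, the integers $|n|\leq N$ are distinct modulo $r/\ell_i$ for each $i$.

\begin{lemma}\label{lm:vdC}
Let $\mathsf U$ and $\mathsf U'$ be tensor products of standard matrices, and suppose that $\ell_s\nmid t$. Then
\[\|\Pi\mathsf U\mathsf T_t\mathsf U'^*\Pi\|\ll_s\ell_s^{-2^{-s}}.\]
\end{lemma}

\begin{proof}
Write $\ell=\ell_s$, and let $\mathsf E$ be multiplication by $\ue(n/r)$. This is a tensor product of multiplications by non-trivial additive characters. Let $j_1,\dots,j_{s-1}$ be independent random integers, each taking the value $j$ with probability $(\ell-|j|)/\ell^2$ for $|j|<\ell$. Then
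\[\bE\,\ue\Big(\frac{\ell_ij_in}r\Big)=\Big|\frac1\ell\sum_{0\leq j<\ell}\ue\Big(\frac{\ell_ijn}r\Big)\Big|^2.\]
The right side is non-negative, and by \eqref{eq:short} it is at least $\frac14$ when $|n|\leq N$. Thus, as Hermitian operators,
\begin{equation}\label{eq:majorant}
\Pi\leq4\,\bE\,\mathsf E^{\ell_ij_i}.
\end{equation}
Define unitary operators by
\[\mathsf G_0=\mathsf U\mathsf T_t\mathsf U'^*,\qquad\mathsf G_i=\mathsf G_{i-1}^*\mathsf E^{\ell_ij_i}\mathsf G_{i-1}\quad(1\leq i<s).\]
Let $v=\Pi v$ be a unit vector. Cauchy's inequality and \eqref{eq:majorant} give
\[\big(\bE\|\Pi\mathsf G_{i-1}v\|\big)^2\leq4\,\bE|\langle\mathsf G_iv,v\rangle|\leq4\,\bE\|\Pi\mathsf G_iv\|.\]
By iteration,
\begin{equation}\label{eq:iterate}
\|\Pi\mathsf G_0v\|^{2^{s-1}}\ll_s\bE|\langle\mathsf G_{s-1}v,v\rangle|.
\end{equation}

Every $\mathsf G_i$ is a tensor product. The factor of $\mathsf E^{\ell_ij_i}$ at $\ell_i$ is the identity, and hence so is that of $\mathsf G_i$. A factor which is diagonal stays diagonal at all later steps. Therefore $\mathsf G_{s-1}$ is diagonal at $\ell_1,\dots,\ell_{s-1}$, and its $(n,n')$ entry vanishes unless $n\equiv n'\pmod{r/\ell}$. On the support of $v$ this forces $n=n'$. If $\mathsf H$ is the factor of $\mathsf G_{s-1}$ at $\ell$, it follows that
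\begin{equation}\label{eq:diagonal}
|\langle\mathsf G_{s-1}v,v\rangle|\leq\max_{n\in\bF_\ell}|\mathsf H(n,n)|.
\end{equation}

Let $(h,\nu,\Lambda)$ and $(h',\nu',\Lambda')$ be the data in \eqref{eq:standard} and \eqref{eq:Lambda} for the factors of $\mathsf U$ and $\mathsf U'$ at $\ell$. The factor of $\mathsf G_0$ at $\ell$ is $\Lambda\mathsf B_t\Lambda'^{-1}$. Suppose that no $j_i$ is zero. Then the factor $\mathsf E_i$ of $\mathsf E^{\ell_ij_i}$ at $\ell$ is multiplication by a non-trivial additive character. Hence $\Lambda^{-1}\mathsf E_i\Lambda$ and $\Lambda'^{-1}\mathsf E_i\Lambda'$ are letters $\mathsf A$ with non-zero parameters. The factor of $\mathsf G_i$ at $\ell$ is $\Lambda'\mathsf W_i\Lambda'^{-1}$, where
\[\mathsf W_1=\mathsf B_{-t}(\Lambda^{-1}\mathsf E_1\Lambda)\mathsf B_t,\qquad\mathsf W_i=\mathsf W_{i-1}^{-1}(\Lambda'^{-1}\mathsf E_i\Lambda')\mathsf W_{i-1}.\]
So $\mathsf W_i$ is an alternating word of length $2^i-1$. The operator $\Lambda'^{-1}$ sends the delta function at $n$ to $x\mapsto\ell^{-1/2}\psi(-h'\overline x-\nu'nx)$. Lemma \ref{lm:words} therefore gives $\mathsf H(n,n)\ll_s\ell^{-1/2}$ for all $n$.

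The probability that some $j_i$ vanishes is at most $s/\ell$. By \eqref{eq:diagonal}, the right side of \eqref{eq:iterate} is $O_s(\ell^{-1/2})$, and the lemma follows.
\end{proof}

The matrices that occur in practice differ slightly from standard ones. Given a standard $\mathsf U$ modulo $p$, form $\mathsf U^\circ$ by omitting $y=0$ from \eqref{eq:standard} and replacing the column $b=0$ by zero. This inserts two orthogonal projections into \eqref{eq:Lambda}, so $\|\mathsf U^\circ\|\leq1$. We extend this notation to tensor products factor by factor.

\begin{lemma}\label{lm:vdC2}
Lemma \ref{lm:vdC} remains true with $\mathsf U^\circ,\mathsf U'^\circ$ in place of $\mathsf U,\mathsf U'$.
\end{lemma}

\begin{proof}
Let $\mathsf U_i$ be the factor of $\mathsf U$ at $\ell_i$. The entries of $\mathsf U_i-\mathsf U_i^\circ$ equal $1/\ell_i$ for $b\neq0$, and are $O(\ell_i^{-1/2})$ for $b=0$ by Weil's bound. So each row has norm $O(\ell_i^{-1/2})$. The non-zero rows of $\Pi((\mathsf U_i-\mathsf U_i^\circ)\otimes\mathrm{Id})$ have disjoint supports, because the integers $|n|\leq N$ are distinct modulo $r/\ell_i$. Hence
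\begin{equation}\label{eq:perturb}
\|\Pi((\mathsf U_i-\mathsf U_i^\circ)\otimes\mathrm{Id})\|\ll\ell_i^{-1/2}.
\end{equation}
If $\ell_1\gg_s\ell_s$, which is the only case that we use, we change one factor at a time. This gives $\|\Pi(\mathsf U-\mathsf U^\circ)\|\ll_s\ell_s^{-1/2}$, and likewise for $\mathsf U'$, as required.

In general, use \eqref{eq:perturb} only for $i=s$. At each of the other primes, the factor of $\mathsf U^\circ\mathsf T_t\mathsf U'^{\circ*}$ is a contraction, and so is an average of two unitary matrices. The proof of Lemma \ref{lm:vdC} uses nothing about those factors except that they are unitary.
\end{proof}

\section{Proof of Theorem \ref{thm:sieve}}\label{sec:sieve}

\subsection{Choosing the moduli}
Put
\[P=MQ^{\frac\kappa2-1},\qquad R=Q/P,\qquad L=R^{1/s}.\]
The hypotheses give
\begin{equation}\label{eq:sizes}
P\geq Q^{\frac\kappa2},\qquad R\geq NQ^{\frac\kappa2},\qquad Q^{\frac\kappa{2s}}\leq L\leq Q^{\frac\kappa5}.
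\end{equation}
With $p$ and the $\ell_i$ running over primes not dividing $hk$, let
\begin{equation}\label{eq:moduli}
\sQ=\{p\ell_1\cdots\ell_s:\ P<p\leq2P,\ \ 2^{i-1}L<\ell_i\leq2^iL\ \ (1\leq i\leq s)\}.
\end{equation}
For large $Q$ these intervals are disjoint, and $hk$ has $O(1)$ prime factors in each of them. The prime number theorem gives the stated size of $\sQ$. By \eqref{eq:sizes}, condition \eqref{eq:short} holds for $r=\ell_1\cdots\ell_s$.

Write $\widehat\alpha(x)=\sum_{m\leq M}\alpha_m\ue(mx)$. Opening the Kloosterman sum in $\sS_{h,k}$, we have
\[B_q(n):=\sum_{m\leq M}\alpha_m\sS_{h,k}(m,n;q)=\sumstar_{b\bmod q}\widehat\alpha\Big(\frac bq\Big)S(h,n+\overline{kb};q).\]
There are $O(R)$ values of $r$, and $L^{2^{-s}}\geq Q^{\delta_0}$. So it suffices to prove, for each fixed $r$, that
\begin{equation}\label{eq:goal}
\varSigma:=\sum_p\sum_{|n|\leq N}|B_{pr}(n)|^2\ll P^4R^3L^{-2^{-s}}\|\alpha\|^2.
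\end{equation}

\subsection{Removing the large prime}
Put $b=b_1r+b_2p$. By twisted multiplicativity,
\[B_{pr}(n)=\sumstar_{b_1\bmod p}S(h\overline r^2,n+\overline{krb_1};p)\,Z_{p,b_1}(n),\]
where
\[Z_{p,b_1}(n)=\sumstar_{b_2\bmod r}\widehat\alpha\Big(\frac{b_1}p+\frac{b_2}r\Big)S(h\overline p^2,n+\overline{kpb_2};r).\]
Let $\ell$ be a prime, and let $x_1,x_2,x_3$ be units modulo $\ell$. After a linear change of the summation variable, the matrix with entries $\ell^{-1}S(x_1,x_2n+x_3\overline b;\ell)\mathbf1_{b\neq0}$ has the form $\mathsf U^\circ$ with $\mathsf U$ standard. We use this observation twice.

First, $Z_{p,b_1}(n)$ depends only on $n$ modulo $r$. We enlarge the sum over $n$ in \eqref{eq:goal} to all classes modulo $pr$ whose reduction modulo $r$ lies in $[-N,N]$. Then $n$ is unrestricted modulo $p$, and the bound $\|\mathsf U^\circ\|\leq1$ at the prime $p$ gives
\[\varSigma\leq4P^2\sum_p\ \sumstar_{b_1\bmod p}\ \sum_{|n|\leq N}|Z_{p,b_1}(n)|^2.\]

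Secondly, the matrix $r^{-1}S(h\overline p^2,n+\overline{kpb};r)\mathbf1_{(b,r)=1}$ equals $\mathsf U_p^\circ$, for some tensor product $\mathsf U_p$ of standard matrices. For real $\theta$ define a function on $\bZ/r\bZ$ by
\[u_\theta(b)=\widehat\alpha\Big(\frac{b+\theta}r\Big).\]
Write $rb_1=tp+a$ with $0<a<p$. As $b_1$ runs over the reduced residues modulo $p$, so does $a$. Also $t\equiv-a\overline p\pmod r$, and $\widehat\alpha(b_1/p+b_2/r)=u_{a/p}(b_2+t)$. Therefore
\begin{equation}\label{eq:reduced}
\varSigma\ll P^2R^2\sum_{a/p}\|\mathsf R_{a/p}u_{a/p}\|^2,\qquad\text{where}\quad\mathsf R_{a/p}=\Pi\mathsf U_p^\circ\mathsf T_{-a\overline p}.
\end{equation}

\subsection{Almost orthogonality}
Divide $[0,1)$ into $K=\lceil M/R\rceil\asymp P^2Q^{-\kappa/2}$ intervals $J$ of length $1/K$. Distinct fractions $a/p$ are at least $1/(4P^2)$ apart, so each $J$ contains $O(Q^{\kappa/2})$ of them.

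If two distinct fractions satisfy $a\overline p\equiv a'\overline{p'}\pmod{\ell_s}$, then $\ell_s$ divides $ap'-a'p$, and they are at least $\ell_s/(4P^2)$ apart. Thus each class of $a\overline p$ modulo $\ell_s$ contains $O(Q^{\kappa/2}/L)$ fractions from $J$. For two fractions in the same class we use the bound $\|\mathsf R_{a/p}\mathsf R_{a'/p'}^*\|\leq1$. For two fractions in different classes, Lemma \ref{lm:vdC2} gives
\[\|\mathsf R_{a/p}\mathsf R_{a'/p'}^*\|\ll L^{-2^{-s}}.\]
The operator $\sum_{a/p\in J}\mathsf R_{a/p}^*\mathsf R_{a/p}$ has the same norm as the block matrix $(\mathsf R_{a/p}\mathsf R_{a'/p'}^*)$. By Schur's test, every vector $u$ therefore satisfies
\begin{equation}\label{eq:cell}
\sum_{a/p\in J}\|\mathsf R_{a/p}u\|^2\ll Q^{\frac\kappa2}L^{-2^{-s}}\|u\|^2.
\end{equation}

For a smooth vector-valued function $f$ and a point $\theta_0\in J$, we have
\[\|f(\theta_0)\|^2\leq2\int_J\big(K\|f(\theta)\|^2+K^{-1}\|f'(\theta)\|^2\big)\ud\theta.\]
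Apply this to $f(\theta)=\mathsf R_{a/p}u_\theta$ at $\theta_0=a/p$. Then use \eqref{eq:cell} for $u_\theta$ and for its derivative $u_\theta'$ with respect to $\theta$. By Parseval's identity,
\[\int_0^1\|u_\theta\|^2\ud\theta=r\|\alpha\|^2,\qquad\int_0^1\|u_\theta'\|^2\ud\theta\leq\Big(\frac{2\pi M}r\Big)^2r\|\alpha\|^2\ll K^2r\|\alpha\|^2.\]
Summing over $J$, we obtain
\[\sum_{a/p}\|\mathsf R_{a/p}u_{a/p}\|^2\ll Q^{\frac\kappa2}L^{-2^{-s}}KR\|\alpha\|^2\ll P^2RL^{-2^{-s}}\|\alpha\|^2.\]
Together with \eqref{eq:reduced}, this proves \eqref{eq:goal} and Theorem \ref{thm:sieve}.\qed

\section{Applying the circle method}

From now on $X$ is large and \eqref{eq:range} holds. Put
\[T=1+h/X,\qquad H=XT,\]
so that $T\leq X^{\frac12-\eta}$. Fix a smooth function $W$ which is supported in $[\frac12,3]$ and equals $1$ on $[1,2]$. Then
\[\sD_h(X)=\int_0^1\ue(hx)\fS_1(x)\fS_2(x)\,\ud x,\]
where
\[\fS_1(x)=\sum_n\lambda_1(n)V\Big(\frac nX\Big)\ue(nx),\qquad\fS_2(x)=\sum_m\lambda_2(m)W\Big(\frac{m-h}X\Big)\ue(-mx).\]

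\subsection{The $GL(2)$ sum on small sets}
Let $q\leq X$, $(a,q)=1$ and $|\beta|\leq1$. Put $c_{q,\beta}(0)=0$ and, for $n\geq1$,
\begin{equation}\label{eq:c}
c_{q,\beta}(\pm n)=\frac{\lambda_2(n)}q\int W\Big(\frac{u-h}X\Big)\ue(-\beta u)\cJ_\pm\Big(\frac{\sqrt{nu}}q\Big)\ud u.
\end{equation}
In this integral $u\asymp H$. After inserting \eqref{eq:bessel}, the phase has derivative $-\beta+\sigma\sqrt{n/u}/q$. Lemma \ref{lm:GL2} and repeated integration by parts give
\begin{equation}\label{eq:dual}
\fS_2\Big(\frac aq+\beta\Big)=\sum_{|n|\leq N}c_{q,\beta}(n)\ue\Big(\frac{n\overline a}q\Big)+O(X^{-A})\quad\text{if}\quad N\gg X^\varepsilon q^2H\Big(|\beta|+\frac1X\Big)^2.
\end{equation}

\begin{lemma}\label{lm:smallsets}
For every measurable set $E\subseteq[0,1]$ and every $1\leq Z\leq X^{\eta/3}$,
\[\int_E|\fS_2(x)|^2\ud x\ll X^{1+\varepsilon}\big(Z^{-1}+Z|E|^{\frac12}\big).\]
\end{lemma}

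\begin{proof}
Put $Q_0=X^{\frac12}$. By Dirichlet's theorem, every $x$ can be written as $a/q+\beta$ with $(a,q)=1$, $q\leq Q_0$ and $|\beta|\leq1/(qQ_0)$. On all these arcs, \eqref{eq:dual} holds with $N=N_0:=X^\varepsilon T$.

First consider $q\leq Q_0/Z$. Plancherel's formula in $\beta$, together with \eqref{eq:bessel} and Lemma \ref{lm:moments}, gives
\[\sum_{|n|\leq N_0}\int_\bR|c_{q,\beta}(n)|^2\ud\beta\ll\frac Xq\sum_{n\leq N_0}\frac{|\lambda_2(n)|^2}{(nH)^{1/2}}\ll\frac{X^\varepsilon Q_0}q.\]
By orthogonality modulo $q$, the integral of $|\fS_2|^2$ over these arcs is
\[\ll X^\varepsilon\sum_{q\leq Q_0/Z}(q+N_0)\frac{Q_0}q\ll X^{1+\varepsilon}(Z^{-1}+X^{-\eta})\ll X^{1+\varepsilon}Z^{-1}.\]

On the other arcs we have $Q_0/Z<q\leq Q_0$ and $|\beta|\leq Z/X$. We claim that
\begin{equation}\label{eq:fourth}
\sum_{Q_0/Z<q\leq Q_0}\ \sumstar_{a\bmod q}\Big|\fS_2\Big(\frac aq+\beta\Big)\Big|^4\ll ZX^{3+\varepsilon}\qquad(|\beta|\leq1/(qQ_0)),
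\end{equation}
where $\beta$ may depend on $a$ and $q$. Given this, the integral of $|\fS_2|^4$ over these arcs is $O(Z^2X^{2+\varepsilon})$, and the lemma follows from Cauchy's inequality.

To prove \eqref{eq:fourth}, insert \eqref{eq:c} and \eqref{eq:bessel} into \eqref{eq:dual}, and apply H\"older's inequality to the integral over $u$. This removes $\beta$. It remains to show that, for $u\asymp H$, $\sigma=\pm1$ and $\varOmega=\varOmega_{\pm,\sigma}$,
\begin{equation}\label{eq:fourth2}
\sum_{Q_0/Z<q\leq Q_0}\ \sum_{b\bmod q}\Big|\sum_{n\leq N_0}\frac{\lambda_2(n)}q\varOmega\Big(\frac{\sqrt{nu}}q\Big)\ue\Big(\frac{2\sigma\sqrt{nu}+nb}q\Big)\Big|^4\ll ZX^{\varepsilon-1}.
\end{equation}
Expand the fourth power. Since $2N_0<q$, the sum over $b$ forces $n_1+n_2=n_3+n_4$. Put $\varDelta=\sqrt{n_1}+\sqrt{n_2}-\sqrt{n_3}-\sqrt{n_4}$. The sum over $q$ then has phase $2\sigma\sqrt u\varDelta/q$. Its derivative is monotonic, and
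\[\frac{T^{1/2}|\varDelta|}{Q_0}\ll\frac{\sqrt u|\varDelta|}{q^2}\ll\frac{X^\varepsilon TZ^2}{Q_0}=o(1).\]
By the Kusmin--Landau inequality, the partial sums over $q$ of this phase are $O(Q_0/(1+T^{1/2}|\varDelta|))$. The weight is $q^{-3}$ times four factors $\varOmega$ or $\overline\varOmega$. Its maximum and its total variation are both $O(ZQ_0^{-1}\prod_i(n_iH)^{-1/4})$. Hence the left side of \eqref{eq:fourth2} is
\begin{equation}\label{eq:quadruples}
\ll\frac ZH\sum_{\substack{n_1+n_2=n_3+n_4\\n_i\leq N_0}}\frac1{1+T^{1/2}|\varDelta|}\prod_{i=1}^4\frac{|\lambda_2(n_i)|}{n_i^{1/4}}.
\end{equation}
By the inequality of the means and by symmetry, we may replace the product by $|\lambda_2(n_1)|^4/n_1$. The relation $n_1+n_2=n_3+n_4$ implies that
\[|\varDelta|=\frac{2|n_1n_2-n_3n_4|}{(\sqrt{n_1n_2}+\sqrt{n_3n_4})\sum_i\sqrt{n_i}}\geq\frac{|(n_3-n_1)(n_4-n_1)|}{4N_0^{3/2}}.\]
So for fixed $n_1$, the sum over the other variables is
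\[\ll X^\varepsilon\sum_{|x|,|y|\leq N_0}\Big(1+\frac{|xy|}{N_0}\Big)^{-1}\ll X^\varepsilon T.\]
By Lemma \ref{lm:moments}, the expression \eqref{eq:quadruples} is $O(X^\varepsilon ZT/H)$. This is \eqref{eq:fourth2}.
\end{proof}

\subsection{Jutila's approximation}
We choose
\[Q=X^{\frac12+\frac\eta6},\qquad M=\frac{Q^3C}{X^{1-\varepsilon}},\qquad N=\frac{Q^2T}{X^{1-\varepsilon}},\qquad\kappa=\frac\eta3.\]
Then $M\geq Q$, $N\geq1$ and $hk\leq Q^4$. By \eqref{eq:range},
\[MN\leq Q^2X^{2\varepsilon-\frac\eta2}\leq Q^{2-\kappa}.\]
Let $\sQ$, $s$, $R$ and $L$ be as in Section \ref{sec:sieve}. The set $\sQ$ is the same for $k$ and for $-k$. Put $\varPhi=\sum_{q\in\sQ}\varphi(q)\gg Q^{2-\varepsilon}$, and define on $\bR/\bZ$
\[I(x)=\frac X{2\varPhi}\sum_{q\in\sQ}\ \sumstar_{a\bmod q}\mathbf1_{|x-a/q|\leq1/X}.\]
Jutila's lemma (see \cite{Ju92} or \cite{Mu13}) states that, for any set of moduli of size $O(Q)$ and for $Q\ll X\ll Q^2$,
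\begin{equation}\label{eq:jutila}
\int_0^1|1-I(x)|^2\ud x\ll\frac{XQ^{2+\varepsilon}}{\varPhi^2}.
\end{equation}
We approximate $\sD_h(X)$ by
\[\sD_h^*(X)=\int_0^1I(x)\ue(hx)\fS_1(x)\fS_2(x)\,\ud x.\]

\begin{lemma}\label{lm:approx}
We have $\sD_h(X)=\sD_h^*(X)+O(X^{1-\frac\eta{48}+\varepsilon})$.
\end{lemma}

\begin{proof}
Put $Y=Q^2/X=X^{\eta/3}$. The fractions $a/q$ are $\gg Q^{-2}$ apart, so $I(x)\ll X^\varepsilon$. Let $E$ be the set on which $|1-I(x)|>Y^{-1/4}$. By \eqref{eq:jutila} we have $|E|\ll X^\varepsilon Y^{-1/2}$. Apply Lemma \ref{lm:smallsets} to $E$ with $Z=Y^{1/8}$, and to $[0,1]$ with $Z=1$. This gives
\[\int_0^1|1-I(x)|^2|\fS_2(x)|^2\ud x\ll X^{1+\varepsilon}Y^{-\frac18}.\]
By Lemma \ref{lm:moments}, $\int_0^1|\fS_1(x)|^2\ud x\ll X^{1+\varepsilon}$. Cauchy's inequality completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Passing to primitive characters}
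For $|\beta|\leq1/X$ and $q\in\sQ$, define functions on $(\bZ/q\bZ)^\times$ by
\[F_q(a)=\fS_1\Big(\frac aq+\beta\Big),\qquad G_q(a)=\sum_{|n|\leq N}c_{q,\beta}(n)\ue\Big(\frac{ha+n\overline a}q\Big).\]
By the definition of $I$ and by \eqref{eq:dual},
\begin{equation}\label{eq:Dstar}
\sD_h^*(X)\ll\frac1\varPhi\sup_{|\beta|\leq1/X}\Big|\sum_{q\in\sQ}\ \sumstar_{a\bmod q}F_q(a)G_q(a)\Big|+X^{-A}.
\end{equation}
Fix $\beta$. Estimating \eqref{eq:c} trivially, we get
\begin{equation}\label{eq:cnorm}
\sum_{|n|\leq N}|c_{q,\beta}(n)|^2\ll\frac{X^2}Q\sum_{n\leq N}\frac{|\lambda_2(n)|^2}{(nH)^{1/2}}\ll X^{1+\varepsilon}.
\end{equation}

Let $G_q^\flat$ be the orthogonal projection of $G_q$ onto the span of the primitive characters.

\begin{lemma}\label{lm:primitive}
For $q\in\sQ$ we have $\|G_q-G_q^\flat\|^2\ll QX^{1+\varepsilon}L^{-1}$.
\end{lemma}

\begin{proof}
For a prime $\ell\mid q$, let $\mathsf P_\ell$ be the average over the component modulo $\ell$ of $(\bZ/q\bZ)^\times$. These are commuting orthogonal projections, and $G_q^\flat=\prod_{\ell\mid q}(1-\mathsf P_\ell)G_q$. Hence $\|G_q-G_q^\flat\|\leq\sum_{\ell\mid q}\|\mathsf P_\ell G_q\|$. With $q'=q/\ell$ we have
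\[\mathsf P_\ell G_q(a)=\frac1{\ell-1}\sum_{|n|\leq N}c_{q,\beta}(n)S(h\overline{q'},n\overline{q'};\ell)\,\ue\Big(\frac{\overline\ell(ha+n\overline a)}{q'}\Big).\]
As $\ell\nmid h$, the Kloosterman sum is at most $2\sqrt\ell$ in absolute value. Also $q'\geq R>2N$. Orthogonality modulo $q'$ and \eqref{eq:cnorm} give $\|\mathsf P_\ell G_q\|^2\ll q'X^{1+\varepsilon}$. Finally, $q$ has $s+1$ prime factors, and all of them exceed $L$.
\end{proof}

Let $F_q^*$ be the function given by Lemma \ref{lm:GL3} for $g(x)=V(x)\ue(\beta Xx)$. By that lemma,
\[\sumstar_{a\bmod q}\big(F_q(a)-F_q^*(a)\big)G_q^\flat(a)\ll X^{-A}.\]
The large sieve gives $\sum_q\|F_q\|^2\ll Q^2X^{1+\varepsilon}$. Next, put $\alpha_m(t)=\overline{\lambda_1(m)}m^{-\frac12+it}$ for $m\leq M$. Lemma \ref{lm:moments} shows that $\|\alpha(t)\|\ll X^\varepsilon$. By orthogonality and the large sieve,
\begin{align*}
\sum_{q\in\sQ}\frac1q\ \sumstar_{a\bmod q}\Big|\sum_m\alpha_m(t)S(m,\pm\overline{ka};q)\Big|^2&\leq\sum_{q\in\sQ}\ \sumstar_{b\bmod q}\Big|\sum_m\alpha_m(t)\ue\Big(\frac{mb}q\Big)\Big|^2\\
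&\ll(Q^2+M)X^\varepsilon.
\end{align*}
Since $M\leq Q^2$, we also have $\sum_q\|F_q^*\|^2\ll Q^2X^{1+\varepsilon}$. Cauchy's inequality and Lemma \ref{lm:primitive} now yield
\begin{equation}\label{eq:replace}
\sum_{q\in\sQ}\ \sumstar_{a\bmod q}\big(F_q(a)-F_q^*(a)\big)G_q(a)\ll Q^2X^{1+\varepsilon}L^{-\frac12}.
\end{equation}

\subsection{Conclusion}
By the definitions of $F_q^*$, $G_q$ and $\sS_{h,k}$,
\[\sumstar_{a\bmod q}F_q^*(a)G_q(a)=\Big(\frac Xq\Big)^{\frac12}\sum_\pm\int_\bR w_\pm(t;q)\sum_{|n|\leq N}c_{q,\beta}(n)\sum_{m\leq M}\alpha_m(t)\sS_{h,\pm k}(m,n;q)\,\ud t.\]
The coefficients $\alpha_m(t)$ do not depend on $q$. For each $t$ and each sign, we sum over $q$ and apply Cauchy's inequality in $(q,n)$. Then \eqref{eq:cnorm} and Theorem \ref{thm:sieve} give
\[\sum_{q\in\sQ}\Big|\ \sumstar_{a\bmod q}F_q^*(a)G_q(a)\Big|\ll X^\varepsilon\Big(\frac XQ\Big)^{\frac12}(QX)^{\frac12}Q^{2-\frac{\delta_0}2}=X^{1+\varepsilon}Q^{2-\frac{\delta_0}2}.\]
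We combine this with \eqref{eq:Dstar}, \eqref{eq:replace} and Lemma \ref{lm:approx}. Since $L\geq Q^{\delta_0}$ and $Q\geq X^{\frac12}$, we obtain
\[\sD_h(X)\ll X^{1-\frac{\delta_0}4+\varepsilon}+X^{1-\frac\eta{48}+\varepsilon}.\]
Theorem \ref{thm:main} follows, with $\delta=2^{-s}\eta/(25s)$ and $s=\lceil15/\eta\rceil$.\qed

\section{Remarks}

The range of Theorem \ref{thm:sieve} cannot be extended to include either of its two ends. If $n$ runs over a complete residue system and $\alpha$ is supported at $m=1$, then each $q$ contributes $\asymp q^3\|\alpha\|^2$, and no power is saved. If $M\geq Q^2$, take $\alpha_m=\overline{\sS_{h,k}(m,0;q)}$ for a single $q\in\sQ$. Then $\|\alpha\|^2\asymp Mq^2$, and this one modulus contributes $\gg Q^4\|\alpha\|^2$. We do not know whether the condition $MN\leq Q^{2-\kappa}$ can be relaxed between the two ends.

The only facts used about $\lambda_1$ are its mean square bound and the analytic continuation and functional equations \eqref{eq:FE} of its twists by primitive characters modulo $q\in\sQ$. Lemma \ref{lm:primitive} disposes of all other characters. This is why Eisenstein series and general levels need no separate treatment.

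We have kept $\pi_2$ fixed. When $\pi_2$ varies, its dual sum becomes longer, which Theorem \ref{thm:sieve} can accommodate. What we lack is a version of Lemma \ref{lm:smallsets} with no loss in the conductor of $\pi_2$.

\end{document}
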